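\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ev}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}

\title{Near-Optimal Online Shadow Tomography by Peer Agreement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Online shadow tomography asks for estimates, each within $\eps$, of the
expectations of $m$ adaptively chosen observables in an unknown
$d$-dimensional quantum state. A mechanism saves copies of the state by
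reusing them, and must then cope with both measurement damage and overfitting.
How the number of copies depends on $\eps$ has remained unresolved: the best
bounds known to us are $O(\sqrt m/\eps^2)$ and
$O(\sqrt{\log d}\,\log m/\eps^3)$. We give the \emph{Peer Agreement} (PA)
mechanism, which up to a factor polylogarithmic in $1/\eps$ uses
\[
\min\Big\{\frac{\sqrt m}{\eps}+\frac1{\eps^2},\
\frac{\sqrt{\log d}\,\log m}{\eps^2}\Big\}
\]
copies. This is optimal up to logarithmic factors in $m$ and $1/\eps$, even
for classical states. The design has parallels with the Correlated Agreement mechanism of
peer prediction. Groups of copies act as peers and are scored against one
another, without access to the true expectations. Every disagreement improves
a learned score matrix, and no score matrix can earn more than a fixed multiple
of the damage that the copies have suffered.
\end{abstract}

\section{Introduction}

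A mechanism holds $N$ copies of an unknown quantum state. An analyst names an
observable, receives an estimate of its expectation, and uses this estimate to
choose the next observable. This is the problem of \emph{online shadow
tomography}~\cite{Aar,AR,BO}. It arises whenever one result suggests the next
question, as in the following settings:
\begin{itemize}
\item \emph{Variational methods.} Each estimate of a cost function determines
which circuit is tried next on the input state.
\item \emph{Diagnosing a device.} Follow-up tests are chosen after seeing which
earlier tests look suspicious.
\item \emph{Reusing a holdout set.} If the state and observables are diagonal,
then copies are samples and observables are statistical queries. This special
case is adaptive data analysis~\cite{DFH,HU}.
\end{itemize}

Using fresh copies for each of $m$ observables costs about $m/\eps^2$ copies at
accuracy $\eps$. Reuse is cheaper, but measurements disturb the copies, and the
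analyst can aim later observables at errors revealed by earlier answers. The
best guarantees that we know of are due to Chen, O'Donnell, Pelecanos and
Wright~\cite{COPW}, who use $O(\sqrt m/\eps^2)$ copies in any dimension and
$O(\sqrt{\log d}\,\log m/\eps^3)$ copies in dimension $d$. The lower bounds
inherited from the classical case are $\Omega(\sqrt m/\eps)$~\cite{SU} and,
apart from a factor $\log(1/\eps)$,
$\Omega(\sqrt{\log d}\,\log m/\eps^2)$~\cite{LT}. A factor of $1/\eps$ is
missing in each regime. We close both gaps by improving the upper bounds.

The usual approach keeps the copies so lightly disturbed that their averages
remain accurate. We allow much more disturbance and correct for it. The
obstacle is that there is no ground truth from which to learn a correction.

Peer prediction faces the same obstacle. The Correlated Agreement (CA)
mechanism of Shnayder, Agarwal, Frongillo and Parkes~\cite{SAFP}, which builds
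on Dasgupta and Ghosh~\cite{DG}, pays a score on a pair of related reports and
subtracts the score on an unrelated pair. The expected payment is the inner
product of the score matrix with a matrix $\Delta$, the joint distribution
minus the product of its marginals. The correlation in $\Delta$ therefore caps
the payment \emph{for every score matrix at once}. This makes it safe to learn
the score matrix from held-out reports, even though the participants influence
what is learned.

We consider an analogous $\Delta$ for the correlation between the history of the interaction
and the copies. When two groups of copies disagree, the sign of the
disagreement tells us how to change their score matrices so as to raise their
combined payment. The payment is capped, so disagreements are rare. A group
that is needed only to settle rare disagreements is hardly disturbed, and it
can take the place of ground truth. We obtain three results:
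\begin{itemize}
\item The \emph{Peer Agreement (PA) mechanism} checks $k$ adaptively chosen
guesses of expectation values, of which it rejects at most $k_0$, using
$\sqrt{k_0}/\eps+1/\eps^2$ copies up to logarithmic factors
(Theorem~\ref{thm:verify}). Thus $1/\eps^2$ rejections cost about as much as
one.
\item Online shadow tomography can be done with either
$\sqrt m/\eps+1/\eps^2$ or $\sqrt{\log d}\,\log(2m)/\eps^2$ copies, times
$O(\log^5(1/\eps))$ (Theorem~\ref{thm:main}).
\item For all $m$ and $d$ and all $\eps\le 2^{-10}$, the smaller of these
bounds is optimal up to logarithmic factors in $m$ and $1/\eps$
(Theorem~\ref{thm:lower}). Among bounds that do not depend on $d$, the first
is optimal up to a factor $O(\log^5(1/\eps))$.
\end{itemize}

The upper bounds for general quantum states are the contribution of this paper.
The lower bound is a variant of known classical arguments, included to cover
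the whole parameter range. Together they show that adaptively questioning a
quantum state takes no more copies, up to logarithms, than adaptively
questioning a probability distribution. For distributions, the question of
whether the terms $\sqrt m/\eps$ and $1/\eps^2$ can simply be added is the
subject of recent work by Gribelyuk et al.~\cite{GLL}, and we claim no priority
for that special case.

\subsection{Related Work}

Aaronson~\cite{Aar} introduced shadow tomography and showed that
$\widetilde O(\log^4m\,\log d/\eps^4)$ copies suffice. Aaronson and
Rothblum~\cite{AR} connected the online problem to differential privacy, and
B\u{a}descu and O'Donnell~\cite{BO} reached
$\widetilde O(\log^2m\,\log d/\eps^4)$. When all observables are known in
advance, an $\eps^{-2}$ dependence has been obtained by Sinha~\cite{Sin}, by
Chen, Li and Liu~\cite{CLL} at very high precision, and with polylogarithmic
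dependence on $m$ by Jeronimo, Huang and Liu~\cite{JHL}. Our analyst is
adaptive. None of our proofs relies on these results.

We use several existing techniques. Threshold tests that do little damage
unless they fire come from~\cite{AR,BO}. Tracking damage by the fraction of
copies that have left their initial state, and charging it to the alarms of a
soft test, follows the Efron--Stein viewpoint of~\cite{COPW}. The reduction
from estimating to checking guesses is standard~\cite{HR,ACHKN,RRS}. Feldman
and Steinke~\cite{FS} exploit the fact that queries of small variance leak
little, and Schoenebeck and Yu~\cite{SY} generalize CA by convex penalties, of
which our quadratic charge is an instance. To our knowledge, the learned
operator corrections and the splitting of observables that keeps them bounded
are new.

Classically, differential privacy gives the rates $\sqrt m/\eps^2$ and
$\sqrt{\log d}\,\log m/\eps^3$ up to logarithms~\cite{BNS}. These are
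essentially optimal for mechanisms whose answers must also be close to the
\emph{sample} averages~\cite{NSSSU,LT}. The PA mechanism makes no such promise,
so those lower bounds do not apply to it.

\section{Model}

Let $\rho$ be a density matrix in dimension $d\ge2$, let $0<\eps\le1/2$, and
put $\ell=\log(1/\eps)$, with $\log$ in base two. A \emph{contraction} is a
Hermitian $d\times d$ matrix of operator norm at most one. We write
$\ev{O}=\tr(\rho O)$. The symbol $\preceq$ is the semidefinite order, a scalar
stands for that multiple of the identity, and $\clip$ truncates a real number
to $[-1,1]$.

An \emph{analyst} is any rule, possibly randomized and possibly depending on
$\rho$, that chooses each question from the earlier answers. A mechanism starts
with $\rho^{\otimes N}$, may measure the copies jointly, and must answer each
question before it sees the next.

\begin{definition}[Accuracy]
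A mechanism is \emph{$(\eps,\delta)$-accurate for $m$ observables} if, for every
$\rho$ and every analyst who submits contractions $O_1,\dots,O_m$, with
probability at least $1-\delta$ all of its answers satisfy
$|a_t-\ev{O_t}|\le\eps$.
\end{definition}

\begin{definition}[Verifier]
A \emph{guess} is a contraction $O$ together with a number $a$. The verdict
$0$ is \emph{right} if $|a-\ev O|\le\eps$. A verdict $\sigma\in\{+1,-1\}$,
called a \emph{rejection}, is right if $\sigma(a-\ev O)\ge\eps/2$. A
\emph{$(k,k_0)$-verifier}, where $1\le k_0\le k$, receives up to $k$ guesses
and stops after its $k_0$th rejection. For every $\rho$ and every analyst, with
probability at least $0.99$ it must give a right verdict on every guess that it
receives.
\end{definition}

In words, a verifier either confirms a guess or says in which direction it is
wrong. Ours will work even if the analyst sees the entire \emph{history}, which
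consists of all guesses and all measurement outcomes so far.

For the analysis, regard each copy as half of a purification $\psi$ of $\rho$.
The mechanism never touches the other half. On one purified copy, let
\[
P=|\psi\rangle\langle\psi|,\qquad Q=1-P .
\]
Our measurements have one Kraus operator per outcome, so given the history the
purified copies are in a pure state $\Xi$, initially $\psi^{\otimes N}$. A
\emph{block} is a set of $n$ copies. For a one-copy operator $Z$, let
$\overline Z$ be its average over the copies of a block. We call $\overline Q$
the \emph{damage} to the block.

\begin{definition}[Delta operators]
Let $\rho_h$ be the state of a uniformly chosen copy in a block, given history
$h$. The \emph{Delta operators} of the block are
$\Delta_h=\Pr(h)\,(\rho_h-\rho)$.
\end{definition}

In the diagonal case these are the rows of the Delta matrix of~\cite{SAFP},
with the history as one signal and a sample point as the other. Suppose that a
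contraction $A_h$, the \emph{score matrix}, is chosen after seeing $h$. Its
expected score on a used copy minus its score on a fresh copy is
$\sum_h\tr(\Delta_hA_h)$. As in CA, this is largest when $A_h$ is the sign of
$\Delta_h$. The mechanism does not know $\Delta_h$, and will have to learn its
score matrices.

\begin{example}\label{ex:missing}
Let $\rho=|0\rangle\langle0|$, and suppose that every copy in a block has been
rotated to $\cos\beta\,|0\rangle+\sin\beta\,|1\rangle$. Let $O$ project onto the
orthogonal vector. Then $\ev O=\sin^2\beta$, but every multiple of $O$ has
value exactly zero on the block. Reweighting the outcomes of $O$ cannot recover
the missing mass.
\end{example}

\section{Scores and Tests}

This section proves three inequalities about a single copy. The first is the
counterpart of the cap on payments in CA.

\begin{definition}[Payment and slack]
The \emph{payment} of a score matrix $A$ is the operator $A-\ev A-A^2$, that
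is, a bonus, minus a penalty, minus a quadratic charge. Its \emph{slack} is
\[
F(A)=5Q-\big(A-\ev A-A^2\big).
\]
\end{definition}

Both depend on $\rho$ and are used only in the analysis.

\begin{lemma}\label{lem:cap}
For every contraction $A$,
\[
Q+\tfrac12A^2\preceq F(A)\preceq 11,\qquad
A^2\preceq2\ev{A^2}+2Q,\qquad \ev{A^2}\preceq4F(A).
\]
\end{lemma}
\begin{proof}
Since $P(A-\ev A)P=0$, we have $A-\ev A=QA+AQ-QAQ-\ev AQ$. Also
$\pm(QA+AQ)\preceq\frac12A^2+2Q$. Hence
$\pm(A-\ev A)\preceq\frac12A^2+4Q$, which gives
$Q+\frac12A^2\preceq F(A)\preceq9Q+\frac32A^2$.

For any vector $\xi$ we have $\|AP\xi\|^2=\ev{A^2}\|P\xi\|^2$ and
$\|A\xi-AP\xi\|\le\|Q\xi\|$. The second claim follows, and so does
\[
\ev{A^2}\|\xi\|^2\le\|AP\xi\|^2+\|Q\xi\|^2\le2\|A\xi\|^2+3\|Q\xi\|^2 .
\]
Finally, $2A^2+3Q\preceq4F(A)$ by the first claim.
\end{proof}

Thus no score matrix, however it was chosen, earns more than five times the
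damage. If a block overestimates $O$, we would like to raise its payment by
adding a multiple of $O$ to $A$. Repeating this would make $A$ large. We move
in a slightly different direction, that of an infinitesimal M\"obius
transformation of the matrix unit ball.

\begin{definition}[Split and step]
Given contractions $A$ and $O$, the \emph{remainder} is $AOA$, the \emph{kept
part} is $B=O-AOA$, and the \emph{corrected observable} is
\[
X=B-AB-BA .
\]
A \emph{step of size $t$} replaces $A$ by $A^+=(A+tB)/(1+4t^2)$.
\end{definition}

The remainder is again a contraction, $\|B\|\le2$, and $\|X\|\le6$.

\begin{lemma}\label{lem:step}
If $|t|\le1/4$, then $A^+$ is a contraction and
$F(A^+)\preceq F(A)-t\,(X-\ev B)+25t^2$.
\end{lemma}
\begin{proof}
Put $C=1-A$ and $H=tO$, so that $0\preceq C\preceq2$. Then
\[
1-(A+tB)=C-CH-HC+CHC .
\]
Expanding $(1-2H)C(1-2H)\succeq0$ gives
$CH+HC\preceq C/2+2HCH\preceq C/2+4t^2$. Also
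$CHC\succeq-|t|C^2\succeq-C/2$. Hence $A+tB\preceq1+4t^2$. The same argument
for $-A$ and $-O$ gives the lower bound, so $A^+$ is a contraction.

Write $A^+=A+tB+Z$, where $Z=-4t^2A^+$ has norm at most $4t^2$. Then
\[
F(A^+)-F(A)+t(X-\ev B)=-Z+\ev Z+AZ+ZA+(tB+Z)^2 ,
\]
and the right side has norm at most $16t^2+(3|t|)^2$.
\end{proof}

So the rate at which a step raises the payment is the error of $X$ as an
estimate of $\ev B$. It remains to see what a measurement does to the slack.

\begin{definition}[Tests]
Fix $\lambda,\tau>0$. A \emph{test} of a Hermitian operator $D$ at threshold $c$
is the measurement with Kraus operators $K_1=\sqrt{p(D-c)}$ (an \emph{alarm})
and $K_0=\sqrt{1-p(D-c)}$ (\emph{silence}). The \emph{logistic} and \emph{ramp}
tests use, respectively,
\[
p(x)=\frac1{1+e^{-\lambda x}}\qquad\text{and}\qquad
p(x)=\sin^2\Big(\frac\pi4\big(1+\clip(x/\tau)\big)\Big).
\]
\end{definition}

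For both tests,
\begin{equation}\label{eq:margin}
p(x)\le e^{-\lambda\tau}\ \text{ if }x\le-\tau,\qquad
1-p(x)\le e^{-\lambda\tau}\ \text{ if }x\ge\tau .
\end{equation}

\begin{lemma}\label{lem:test}
Let $X$ and $F$ be Hermitian operators on the same purified copy, with
$\|X\|\le6$ and $0\preceq F\preceq11$. Consider a test of $D=X/n+D'$, where $D'$
acts on other copies, and let $\Lambda=K_0FK_0+K_1FK_1-F$.
\begin{enumerate}
\item[(a)] For a ramp test, $\Lambda\preceq(n\tau)^{-2}(29X^2+6F)$.
\item[(b)] For a logistic test with $n\ge6\lambda$,
$\Lambda\preceq100(\lambda/n)^2\,K_1(X^2+F)K_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $D'$ commutes with $X$ and $F$, we may work in one of its eigenspaces. There
$D-c=y+X/n$ for a real number $y$. Let $\kappa_0=\sqrt{1-p}$ and
$\kappa_1=\sqrt p$, and put $G_i=K_i-\kappa_i(y)$ and $S=G_0^2+G_1^2$. Since
$K_0^2+K_1^2=1$,
\[
\Lambda=-\tfrac12\sum_i[K_i,[K_i,F]]=-\tfrac12\sum_i[G_i,[G_i,F]]
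=\sum_iG_iFG_i-\tfrac12(SF+FS).
\]
Suppose that $S\preceq wX^2$ for some $w>0$. Because $S$ is a function of $X$,
we have $S^2\preceq36w^2X^2$. Using $-(SF+FS)\preceq S^2/w+wF^2$ and
$F^2\preceq11F$, we get
\begin{equation}\label{eq:basic}
\Lambda\preceq11wX^2+18wX^2+\tfrac{11}2wF\preceq w\,(29X^2+6F).
\end{equation}

For a ramp test the plane curve $(\kappa_0,\kappa_1)$ has speed at most
$1/\tau$. We may take $w=(n\tau)^{-2}$, which proves (a).

For a logistic test its squared speed is $\lambda^2p(1-p)/4$. Moreover
$0\le(\ln p)'\le\lambda$, so within distance $6/n$ of $y$ the function $p$ stays
within a factor $e$ of $p(y)$. We may therefore take $w=(\lambda/n)^2p(y)$.
Write $K_1=\sqrt{p(y)}\,U$. On an eigenvector of $X$ with eigenvalue $x$, the
operator $U$ equals $e^z$ with $|z|\le|x|/12\le1/2$. Thus
$X^2\preceq e\,UX^2U$ and $(U-1)^2\preceq X^2/36$. The latter gives
\[
F\preceq2UFU+2(U-1)F(U-1)\preceq2UFU+X^2 .
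\]
So $29X^2+6F\preceq U(35e\,X^2+12F)U$, and (b) follows from \eqref{eq:basic}.
\end{proof}

Two features of this bound will matter. It is small when $X^2$ and $F$ are
small, and in part (b) it is charged only to alarms.

\section{The Peer Agreement Mechanism}

\subsection{A Single Peer}

A peer handles an observable by passing it along a row of blocks. Each block
estimates its kept part and hands the remainder to the next.

\begin{definition}[Peer]
A \emph{peer} consists of $R$ blocks with score matrices $A_1,\dots,A_R$. Given
a contraction $O$, put $O_1=O$ and $O_{r+1}=A_rO_rA_r$. Let $B_r$ and $X_r$ be
the kept part and corrected observable for $A_r$ and $O_r$. The peer's
\emph{report} and \emph{potential} are the operators
\[
E=\sum_{r=1}^R\overline{X_r},\qquad
\Phi=\sum_{r=1}^R2^r\,\overline{F(A_r)},
\]
where the $r$th average is over block $r$. A \emph{move of size $s$} takes a
step of size $s2^{-r}$ in every block $r$, with all $B_r$ computed before the
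move.
\end{definition}

\begin{example}
In Example~\ref{ex:missing}, suppose that the first block has learned
$A_1=-uO$. It keeps $(1-u^2)O$ and passes on $u^2O$. As $u$ approaches one,
responsibility for the missing mass shifts to the second block.
\end{example}

Later blocks carry exponentially larger weights in the potential. This is
affordable because they see only remainders, whose second moments are bounded
by the slack of the preceding block. Put
\[
\theta=20000\,(\lambda/n)^2,\qquad\theta'=6000\,(n\tau)^{-2}.
\]

\begin{lemma}\label{lem:peer}
Let $n\ge6\lambda$. In (b) and (c), consider a test of $\pm E+D'$, where $D'$
acts outside the peer.
\begin{enumerate}
\item[(a)] After a move of size $s$, with $|s|\le1/2$, the new potential
satisfies
\[
0\preceq\Phi^+\preceq(1+4|s|2^{-R})\,\Phi-s\,(E-\ev O)+25s^2 .
\]
\item[(b)] For a logistic test,
$K_0\Phi K_0+K_1\Phi K_1\preceq\Phi+\theta\,K_1(1+\Phi)K_1$.
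\item[(c)] For a ramp test,
$K_0\Phi K_0+K_1\Phi K_1\preceq\Phi+\theta'(1+\Phi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The new score matrices are contractions, so $\Phi^+\succeq0$ by
Lemma~\ref{lem:cap}. Summing Lemma~\ref{lem:step} with weights $2^r$, and using
$\sum_rB_r=O-O_{R+1}$, gives
\[
\Phi^+\preceq\Phi-s\big(E-\ev O+\ev{O_{R+1}}\big)+25s^2 .
\]
By Lemma~\ref{lem:cap},
$|\ev{O_{R+1}}|\le\ev{A_R^2}\preceq4\overline{F(A_R)}\preceq4\cdot2^{-R}\Phi$.
This proves (a).

Set $A_0=1$. For every vector $\xi$ we have $\|O_r\xi\|\le\|A_{r-1}\xi\|$, and
so
\[
\|X_r\xi\|\le2\|B_r\xi\|+2\|A_r\xi\|\le2\|A_{r-1}\xi\|+4\|A_r\xi\| .
\]
By Lemma~\ref{lem:cap},
\[
X_r^2\preceq8A_{r-1}^2+32A_r^2\preceq16\ev{A_{r-1}^2}+64F(A_r).
\]
The scalar $\ev{A_{r-1}^2}$ equals one for $r=1$. For $r\ge2$ it is at most
$4\overline{F(A_{r-1})}$, with the average taken over block $r-1$. Therefore
\[
\sum_r2^r\,\overline{X_r^2}\preceq32+192\,\Phi .
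\]
Apply Lemma~\ref{lem:test} to each copy of each block $r$, with $X=\pm X_r$ and
$F=F(A_r)$, and sum with weights $2^r/n$. Since $100\cdot193\le20000$ and
$29\cdot192+6\le6000$, we obtain (b) and (c).
\end{proof}

\subsection{Scoring Peers Against One Another}

Part (a) of Lemma~\ref{lem:peer} involves $\ev O$, which the mechanism does not
know. This term cancels when two peers move in opposite directions. The
mechanism has two modes, which differ in how they test guesses. Its parameters,
with constants that we have not optimized, are
\begin{gather*}
L=\lceil2\ell\rceil,\qquad \tau=\frac{\eps}{24L},\qquad\eta=\frac\tau{76},\qquad
R=\Big\lceil\log\frac1\tau\Big\rceil,\qquad M=\Big\lceil\frac1{\tau^2}\Big\rceil,\\
T=2L(k+M),\qquad\zeta=\frac{10^{-7}}{TR\,2^L},\qquad
\lambda=\frac{\ln(1/\zeta)}\tau,\\
n=\begin{cases}
\big\lceil10^6\lambda\sqrt{k_0+M}\,\big\rceil&\text{in logistic mode,}\\[2pt]
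\big\lceil10^6\big(\lambda\sqrt M+\sqrt k/\tau\big)\big\rceil&\text{in ramp mode.}
\end{cases}
\end{gather*}

\begin{definition}[PA mechanism]
Divide $N=LRn$ copies into $L$ peers, with all score matrices initially zero.
On a guess $(O,a)$, make \emph{passes} as follows until there is a verdict.
\begin{enumerate}
\item Form the reports $E_1,\dots,E_L$ for $O$ from the current score matrices.
\item For $j=1,\dots,L-1$ and $\sigma=\pm1$, apply the logistic test to
$\sigma(E_j-E_{j+1})$ at threshold $2\tau$. An alarm is called a
\emph{disagreement}. On a disagreement, peer $j$ makes a move of size
$\sigma\eta$, peer $j+1$ makes a move of size $-\sigma\eta/2$, and the pass ends
at once. After the $M$th disagreement of the whole run, abort.
\item If there was no disagreement, test $\sigma(a-E_1)$ at threshold $3\eps/4$
for $\sigma=\pm1$, using the test named by the mode. At the first alarm, return
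its $\sigma$. If both tests are silent, return $0$.
\end{enumerate}
\end{definition}

Fix $\rho$ and the analyst, whom we may take to be deterministic. For the
analysis, stop the run immediately after its first wrong verdict, if there is
one. There are at most $k+M$ passes, and so at most $T$ tests. With $\Phi_j$ the
potential of peer $j$, let
\[
\Psi=\sum_{j=1}^L2^j\,\Phi_j,\qquad Y=\langle\Xi|\Psi|\Xi\rangle .
\]
The number $Y$ is determined by the history. It starts at zero and is never
negative.

\begin{lemma}\label{lem:rare}
At the end of the stopped run, $\Ex[Y]\le4\cdot10^{-7}$. The probability that
this run aborts is less than $10^{-3}$.
\end{lemma}
\begin{proof}
Let $\omega=4\eta2^{-R}$. The parameters satisfy $n\ge6\lambda$,
$\omega M\le1/4$ and $\theta M\le2\cdot10^{-8}$, and the last of these implies
$3\theta\le\eta\tau/8$. In addition, $\theta k_0\le2\cdot10^{-8}$ in logistic
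mode and $\theta'k\le10^{-8}$ in ramp mode.

Define a discount $\Gamma$, initially one. Multiply it by
$(1-\theta)/(1+\omega)$ at each disagreement, by $1-\theta$ at each rejection in
logistic mode, and by $1/(1+\theta')$ at each ramp test. By the bounds above,
$1/2\le\Gamma\le1$ throughout. We bound the expected change in $\Gamma Y$ over
one test, given the history. Let $q=\langle\Xi|K_1^2|\Xi\rangle$ be the
probability of an alarm.

First consider a test of $D=\sigma(E_j-E_{j+1})$. The potentials of the other
peers commute with the test, so Lemma~\ref{lem:peer}(b) gives
\begin{equation}\label{eq:cost}
K_0\Psi K_0+(1-\theta)K_1\Psi K_1\preceq\Psi+3\cdot2^j\theta\,K_1^2 .
\end{equation}
Let $\Psi^+$ be the potential after the two moves. Apply
Lemma~\ref{lem:peer}(a) to both peers. The terms in $\ev O$ have coefficients
$2^j\sigma\eta$ and $-2^{j+1}\sigma\eta/2$, and they cancel. As $38\eta=\tau/2$,
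we are left with
\[
\Psi^+\preceq(1+\omega)\Psi-2^j\eta D+38\cdot2^j\eta^2
=(1+\omega)\Psi-2^j\eta\,(D-\tau/2).
\]
For $x<\tau$ we have
$p(x-2\tau)(\tau-x)\le\zeta e^{-\lambda(\tau-x)}(\tau-x)\le\zeta$, because
$\lambda\ge1$. Hence $K_1(D-\tau)K_1\succeq-\zeta$, and
\[
K_1\Psi^+K_1\preceq(1+\omega)K_1\Psi K_1
-2^j\eta\Big(\frac\tau2K_1^2-\zeta\Big).
\]
Multiply this by $(1-\theta)/(1+\omega)\in[1/2,1]$ and combine it with
\eqref{eq:cost}:
\[
K_0\Psi K_0+\frac{1-\theta}{1+\omega}\,K_1\Psi^+K_1
\preceq\Psi-2^j\frac{\eta\tau}8K_1^2+2^L\zeta .
\]
Since $2^j\Gamma\ge1$, the expected change in $\Gamma Y$ is at most
$-q\eta\tau/8+2^L\zeta$.

A test of a guess involves only peer 1. In logistic mode,
Lemma~\ref{lem:peer}(b) gives
$K_0\Psi K_0+(1-\theta)K_1\Psi K_1\preceq\Psi+2\theta K_1^2$. The expected change
is at most $2\theta q$, for an expected total of at most $2\theta k_0$. In ramp
mode, Lemma~\ref{lem:peer}(c) gives
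$K_0\Psi K_0+K_1\Psi K_1\preceq(1+\theta')\Psi+2\theta'$. The expected change is
at most $2\theta'$, for a total of at most $4\theta'k$. Either total is less
than $10^{-7}$.

Nothing else changes $\Gamma Y$. Summing over the tests,
\[
\Ex[\Gamma Y]+\frac{\eta\tau}8\,\Ex[\text{number of disagreements}]
\le10^{-7}+T2^L\zeta\le2\cdot10^{-7}.
\]
The first claim follows from $\Gamma\ge1/2$. The second follows from Markov's
inequality and $M\eta\tau/8\ge1/608$.
\end{proof}

The last peer has weight $2^L\ge\eps^{-2}$, so its expected potential is a small
fraction of $\eps^2$. A wrong verdict would force it to be much larger.

\begin{theorem}\label{thm:verify}
In either mode, the PA mechanism is a $(k,k_0)$-verifier. The number of copies
is
\[
O\Big(\ell^3\log\frac k\eps\cdot\Big(\frac{\sqrt{k_0}}\eps+\frac\ell{\eps^2}\Big)\Big)
\ \text{ in logistic mode,}\qquad
O\Big(\frac{\ell^3\sqrt k}\eps+\frac{\ell^4\log(k/\eps)}{\eps^2}\Big)
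\ \text{ in ramp mode.}
\]
\end{theorem}
\begin{proof}
The counts follow from $L,R=O(\ell)$ and $\ln(1/\zeta)=O(\log(k/\eps))$. Let $W$
be the event that the stopped run ends in a wrong verdict. By
Lemma~\ref{lem:rare}, it is enough to show that $\Pr(W)\le0.006$.

Fix the history up to the start of a pass, with guess $(O,a)$. The reports
$E_1,\dots,E_L$ act on disjoint copies, and every test in the pass is a function
of them. Each of the three verdicts corresponds to one sequence of outcomes.
Fix a wrong verdict, and let $K$ be the product of the Kraus operators along its
sequence.

Call a joint eigenvalue $(x_1,\dots,x_L)$ of the reports \emph{plausible} if,
along this sequence, every test with an alarm has value at least its threshold
minus $\tau$, and every silent test has value at most its threshold plus $\tau$.
By \eqref{eq:margin}, $K^2\preceq\zeta$ on every other joint eigenspace. A
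plausible eigenvalue has $|x_j-x_{j+1}|\le3\tau$ for all $j$, and so
$|x_1-x_L|\le\eps/8-\tau$. There are two cases.
\begin{itemize}
\item If the wrong verdict is $0$, let $\nu$ be the sign of $a-\ev O$. Then
$\nu(a-\ev O)>\eps$ and $\nu(a-x_1)\le3\eps/4+\tau$.
\item If it is a rejection $\sigma$, let $\nu=-\sigma$. Then
$\sigma(a-\ev O)<\eps/2$ and $\sigma(a-x_1)\ge3\eps/4-\tau$.
\end{itemize}
In both cases $\nu(x_1-\ev O)\ge\eps/4-\tau$, and thus
$\nu(x_L-\ev O)\ge\eps/8$. The sign $\nu$ does not depend on the eigenvalue.
The operator $H=\nu(E_L-\ev O)$ has norm at most $6R+1$, so
\[
K\,(H-\eps/8)\,K\succeq-(6R+2)\,\zeta .
\]
Take expectations, and sum over the wrong verdicts and the passes. With $H$ and
$\Xi$ now referring to the end of the stopped run, this gives
\begin{equation}\label{eq:wrong}
\Ex\big[\one_W\langle\Xi|H|\Xi\rangle\big]
\ge\frac\eps8\Pr(W)-3(k+M)(6R+2)\zeta\ge\frac\eps8\Pr(W)-10^{-6}\eps .
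\end{equation}

On the other hand, let $s=\eps/400$, and imagine that peer $L$ makes a move of
size $\nu s$ at the end of the run. No score matrix changed during the final
pass, so Lemma~\ref{lem:peer}(a) gives
\[
sH\preceq2\Phi_L+25s^2\preceq2\eps^2\Psi+25s^2 .
\]
Together with \eqref{eq:wrong} and Lemma~\ref{lem:rare}, this yields
\[
\frac{\eps^2}{6400}\Pr(W)=\Big(\frac{s\eps}8-25s^2\Big)\Pr(W)
\le2\eps^2\,\Ex[Y]+10^{-6}s\eps\le9\cdot10^{-7}\eps^2 .
\]
Hence $\Pr(W)\le0.006$.
\end{proof}

\section{The Copy Complexity of Online Shadow Tomography}

We now turn verdicts into estimates, and then show that the resulting bounds
cannot be improved by more than logarithmic factors.

\subsection{From Verification to Estimation}

\begin{theorem}\label{thm:main}
For all $m\ge1$, $d\ge2$ and $\eps,\delta\in(0,1/2]$, there is a mechanism that
is $(\eps,\delta)$-accurate for $m$ observables and uses
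\[
O\bigg(\min\Big\{\frac{\sqrt m}\eps+\frac1{\eps^2},\
\frac{\sqrt{\log d}\,\log(2m)}{\eps^2}\Big\}\cdot
\log^5\frac1\eps\cdot\log\frac1\delta\bigg)
\]
copies.
\end{theorem}
\begin{proof}
First let $\delta=0.01$. For each observable we submit guesses to a verifier
until one receives verdict $0$, and we answer with that guess. We need only
count guesses and rejections when all verdicts are right. If the verifier
aborts or its budget runs out, we answer arbitrarily.

For the first bound, use bisection on $[-1,1]$. A right rejection says which
half of the current interval contains $\ev O$, and once the interval is shorter
than $\eps$ no rejection of its midpoint is right. So $k=k_0=O(m\ell)$ suffices.
Ramp mode then uses $O(\ell^{7/2}\sqrt m/\eps+\ell^4\log(m/\eps)/\eps^2)$
copies. The second term is $O(\ell^5/\eps^2)$ if $m\le\eps^{-4}$, and it is
$O(\ell^4\sqrt m/\eps)$ otherwise.

For the second bound, use matrix multiplicative weights~\cite{AK,ACHKN}. If the
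$i$th rejection has sign $\sigma$ and observable $O$, put $C_i=\sigma O$. Let
$\beta=\eps/4$. After $i-1$ rejections, guess $a=\tr(\hat\rho_iO)$, where
$\hat\rho_i$ is the state proportional to $\exp(-\beta\sum_{i'<i}C_{i'})$. The
Golden--Thompson inequality and $e^{-\beta C_i}\preceq1-\beta C_i+\beta^2$ show
that after $u$ rejections
\[
\exp\Big(-\beta\sum_{i\le u}\ev{C_i}\Big)
\le\tr\exp\Big(-\beta\sum_{i\le u}C_i\Big)
\le d\,\exp\Big(u\beta^2-\beta\sum_{i\le u}\tr(\hat\rho_iC_i)\Big).
\]
A right rejection has $\tr(\hat\rho_iC_i)-\ev{C_i}\ge\eps/2$, so
$u\le16\ln d/\eps^2$. Take $k_0=\lfloor16\ln d/\eps^2\rfloor+1$ and $k=m+k_0$. If
$k_0\ge m$, the second bound already follows from the first. Otherwise $k\le2m$,
and logistic mode gives it.

For general $\delta$, run an odd number $b$ of independent instances and answer
with their median. Fix $\rho$. For one instance with history $h$, let $V(h)$ be
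the supremum, over analysts, of the conditional probability that it has given or
will give an inaccurate answer. Initially $V\le0.01$, and no choice of the next
observable increases $V$ in expectation. Given their histories, the instances
respond independently. The product of $V$ over any fixed set of instances is
therefore a supermartingale, and at the end it indicates whether all of them
have failed. By a union bound, a majority fails with probability at most
$2^b(0.01)^{b/2}=5^{-b}$. So $b=O(\log(1/\delta))$ suffices.
\end{proof}

\subsection{Optimality}

The proof below combines interactive fingerprinting with one-time
pads~\cite{HU,SU} and a reconstruction step, in the manner of~\cite{BUV,LT}.

\begin{theorem}\label{thm:lower}
Let $\eps\le2^{-10}$. A mechanism that is $(\eps,1/3)$-accurate for $m$
observables uses $\Omega(1/\eps^2)$ copies. If $d\ge\eps^{-8}$, it also uses
$\Omega(\min\{\sqrt m/\eps,\sqrt{\log d}/\eps^2\})$ copies. Both claims hold for
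diagonal states and observables.
\end{theorem}
\begin{proof}
In the diagonal case the mechanism is a randomized algorithm holding $N$
independent samples. The first claim is the usual bound for distinguishing signs
with means $2\eps$ and $-2\eps$.

Let $\alpha=2^{-9}$, and let $G$ be the largest power of two with
$G\le\alpha^2/(4\eps^2)$. If $m<G$, the second claim follows from the first.
Otherwise let $J=\min\{\lfloor m/G\rfloor,\lfloor(\log d)/4\rfloor\}\ge1$. It
suffices to show that $N\ge16G\sqrt J$, so suppose not.

Take $G$ groups of $U=2^{23}N$ users. Give each user $i$ an independent uniform
key $y_i\in\{\pm1\}^J$, known to the analyst, and let $\rho$ be uniform on the
pairs $(i,y_i)$. The domain of all pairs $(i,y)$ has size
$GU2^J\le2^{27}G^24^J\le\eps^{-4}\sqrt d\le d$. Let $I$ be the set of sampled
users.

The analyst gives every user a wealth $W_i$, initially one, and plays $J$
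rounds. In round $t$ she sets $w_i=W_i/16$ if $W_i\le16$, and $w_i=0$ otherwise.
For each group $g$ she draws $\gamma_g$ uniformly from $[-1/2,1/2]$, and then
independent signs $b_i$ with means $\gamma_gw_i$ for its users. Let $\mu_g$ and
$\bar w_g$ be the group averages of $b_i$ and $w_i$, and let $c_i=b_iy_{i,t}$.
With $\mathsf H$ a $G\times G$ Hadamard matrix, she asks the $G$ observables
\[
(i,y)\mapsto\mathsf H_{h,g(i)}\,c_i\,y_t,\qquad h=1,\dots,G,
\]
where $g(i)$ is the group of $i$. Their expectations form the vector
$\mathsf H\mu/G$. From the vector $a$ of answers she computes
$\hat\mu=\mathsf H^{\top}a$, and for each user $i$ of group $g$ she sets
\[
e_g=\clip\Big(\frac{\hat\mu_g-\gamma_g\bar w_g}{2\alpha}\Big),\qquad
z_i=\frac{b_i}{1+\gamma_gw_ib_i},\qquad
W_i\leftarrow W_i-\frac8{\sqrt J}\,w_ie_gz_i .
\]
Given the past and $\gamma_g$, the variable $z_i$ has mean zero and variance at
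most $4/3$. Since $|z_i|\le2$, wealth stays nonnegative.

If all answers are accurate, then
$\|\hat\mu-\mu\|_2^2\le G^2\eps^2\le G\alpha^2/4$, so at least three quarters of
the groups have $|\hat\mu_g-\mu_g|\le\alpha$. Let $\mathcal A_g$ be the event
$|\hat\mu_g-\gamma_g\bar w_g|<2\alpha$. By Chebyshev's inequality for $\mu_g$,
the average over $g$ of $\Pr(\mathcal A_g)$ is at least
$1/2-1/(U\alpha^2)\ge15/32$.

For $i\notin I$ the key bit $y_{i,t}$ has not been used before. These users'
values $c_i$ are thus uniform and independent of the past, the $\gamma_g$ and
all the $b_i$. Condition on these values, the past, the sample and the
mechanism's coins. Then $\hat\mu$ is a function of $(b_i)_{i\in I}$ alone. This
has two consequences.

First, the wealths of users outside $I$ are uncorrelated martingales with mean
one and second moment at most $(1+1/(3J))^J\le2$. As
$16w_i\ge W_i-W_i^2/16$,
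\[
16\,\Ex[\bar w_g\one_{\mathcal A_g}]\ge\Pr(\mathcal A_g)-N/U-\sqrt{2/U}-1/8 .
\]
The right side is at least $1/4$ on average over $g$.

Second, condition also on the draws in the other groups, and let
$f(\gamma)=\Ex[e_g\mid\gamma_g=\gamma]$. The derivative in $\gamma$ of the
log-probability of $b_i$ is $w_iz_i$. So $f$ is Lipschitz, and almost everywhere
\[
f'(\gamma)=\Ex\Big[e_g\sum_{i\in I\cap g}w_iz_i\Bigm|\gamma\Big]
-\frac{\bar w_g}{2\alpha}\Pr(\mathcal A_g\mid\gamma).
\]
Integrating over $[-1/2,1/2]$, and using $|f|\le1$, gives
\[
\Ex\Big[e_g\sum_{i\in I\cap g}w_iz_i\Big]
\ge256\,\Ex[\bar w_g\one_{\mathcal A_g}]-2 ,
\]
which is at least $2$ on average over $g$. The total wealth of $I$ therefore
falls in expectation by at least $16G/\sqrt J$ in each of the $J$ rounds. It
starts at $|I|\le N$ and is never negative, so $N\ge16G\sqrt J$, a
contradiction.
\end{proof}

If $d<\eps^{-8}$, then $\sqrt{\log d}=O(\sqrt\ell)$ and the bound
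$\Omega(1/\eps^2)$ is already enough. For all $m$ and $d$, all $\eps\le2^{-10}$,
and $\delta=1/3$, the copy complexity is therefore
\[
\min\Big\{\frac{\sqrt m}\eps,\ \frac{\sqrt{\log d}}{\eps^2}\Big\}+\frac1{\eps^2}
\]
to within one factor of $\log(2m)$ and a power of $\log(1/\eps)$. The factor
$\log(2m)$ is absent when the dimension is unrestricted. In bounded dimension,
the lower bound of Lyu and Talwar~\cite{LT} shows that it cannot in general be
removed.

\section{Conclusion}

We have determined, up to logarithmic factors, how many copies of a quantum
state are needed to answer adaptively chosen observables. The PA mechanism
saves nearly a factor of $1/\eps$ in the leading term, both with and without a
bound on the dimension. It lets its copies be damaged, and it learns to correct
them from the disagreements between peers, whose number is limited by a cap on
payments like the one behind Correlated Agreement. Two questions remain: (i) how
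much of the factor $\log^5(1/\eps)$ is necessary, and (ii) whether the
dimension-free rate can be reached in time polynomial in the number of qubits,
since our mechanism stores and multiplies $d\times d$ matrices.

\end{document}
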